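# Finite-time blow-up for the nonrelativistic Vlasov–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, compactly supported data for the one and one-half dimensional nonrelativistic Vlasov–Maxwell system whose solution loses $C^1$ regularity in finite time. There is no forcing and no boundary, and the fields and particle velocities stay bounded. As a consequence, smooth solutions of the three-dimensional two-species system on a torus can blow up.

## 1. Introduction

For $x\in\mathbb R$ and $v\in\mathbb R^2$, consider

$$
\begin{gathered}
\partial_tf+v_1\partial_xf+(E_1+v_2B)\partial_{v_1}f+(E_2-v_1B)\partial_{v_2}f=0,\\
\partial_tE_1=-j_1,\quad \partial_xE_1=\rho,\quad \partial_tE_2+\partial_xB=-j_2,\quad \partial_tB+\partial_xE_2=0.
\end{gathered}\tag{1}
$$

Here $\rho=\int f\,dv$, $j=\int vf\,dv$, and we normalize $E_1=-\int_x^\infty\rho$.

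### Previous results

Nguyen, Nguyen and Strauss [NNS] proved that the relativistic version of (1) has global classical solutions in an interval when an external magnetic field keeps the plasma off the walls. Confinement removes the singularities created at a boundary; see also [JSW]. They also recall the basic open question of whether the global weak solutions of DiPerna and Lions [DL] are regular.

For relativistic particles in the whole space the known results are positive. Glassey and Strauss [GS] showed that bounded momenta prevent singularities. Glassey and Schaeffer proved global regularity in reduced dimensions, beginning with [GSc]. A recent preprint [O] announces it for one species in $\mathbb R^3$.

For nonrelativistic particles, local smooth solutions [W, A, D] and global weak solutions [DL] have been known since the 1980s. Global regularity has remained open even for (1). The best results I know are the following.

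- Glassey, Pankavich and Schaeffer [GPS], who state the problem, proved that the fields and the support of $f$ stay bounded, and that $\nabla f$ stays bounded away from $|v_1|=1$. They proved global regularity when $f^0$ is even in $v_2$ and $E_2^0=B^0=0$.
- Pankavich and Schaeffer [PS] proved global regularity after adding a Fokker–Planck term.

### New results

**Theorem 1.** For every $\varepsilon>0$ there are $0\le f^0\in C_c^\infty(\mathbb R\times\mathbb R^2)$ and $E_2^0,B^0\in C_c^\infty(\mathbb R)$ whose smooth solution of (1) has maximal existence time $T_*<\varepsilon$. On $[0,T_*)$ we have $f,|E|,|B|\le\varepsilon$, and $f$ is supported within distance $\varepsilon$ of $(x,v)=(0,(1,1))$. Moreover,
$$\limsup_{t\uparrow T_*}\|\partial_x(E_2,B)(t)\|_{L^\infty}=\infty .$$

**Corollary 2.** The gradient of the field also blows up in finite time, from smooth data with bounded velocity support, in each of these settings.

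(a) System (1) with a suitable fixed neutralizing background in $C_c^\infty$, so that the energy is finite. This is the setting of [GPS].

(b) The three-dimensional nonrelativistic Vlasov–Maxwell system on $\mathbb T^3\times\mathbb R^3$, for a neutral plasma of two species.

(c) System (1) on $(-5,5)$ with any external confining magnetic field that vanishes on $[-2,2]$.

By (c), the theorem of [NNS] fails for nonrelativistic particles, although the plasma stays confined. I do not prove blow-up for finite-energy data on all of $\mathbb R^3$, and I do not address uniqueness after $T_*$.

### The mechanism

A particle with $v_1\approx1$ travels with a right-moving light wave and sees it as a static force. If this force has a hyperbolic point, it stretches a very faint cloud of particles into an exponentially thin filament. The filament then folds.

With a weak left-moving wave, the *control*, we make the fold travel at the speed of light to high order. The fold then radiates coherently. The new wave has the same shape as the old one, with much smaller amplitude and much larger gradient. Infinitely many such stages fit into a finite time, and all the clouds and controls can be placed in the initial data.

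Building a singularity from infinitely many layers, each amplified by the preceding ones, is an idea of Córdoba, Martínez-Zoroa and Zheng [CMZ]. The last step, a contradiction with stability, is also used in the Euler construction presented in [Z]. The conserved momentum $v_2+A$ is used as in [NNS, GPS]. We also use two classical devices, Melnikov integrals and the decomposition of a kinetic density into cold fluids.

## 2. A stability lemma

We use the standard local theory, which follows from $H^s$ energy estimates as in [W, A, D]. Smooth data with compactly supported $f$ give a local smooth solution that depends continuously on the data. It is unique among $C^1$ solutions with bounded velocity support. It continues as long as the velocity support and the $W^{1,\infty}$ norms stay bounded.

Put $B_\pm=(B\pm E_2)/2$, $\mathcal E=(E_1,B_+,B_-)$, $u=(f,\mathcal E)$ and $y=x-t$. The field equations become
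$$(\partial_t\pm\partial_x)B_\pm=\mp\tfrac12j_2,\qquad \partial_tE_1=-j_1.\tag{2}$$

The construction has one large parameter $S_0$. As $S_0\to\infty$, the total time tends to zero, and so does the sum of the sup norms of all inserted waves and densities. Particles are inserted at distance $o(1)$ from $(0,(1,1))$. Integrating (2) and the characteristic equations, a continuity argument gives the following for every solution below, exact or approximate:
$$f,\ |\mathcal E|=o(1),\qquad \operatorname{supp}f\ \text{is within }o(1)\text{ of }(0,(1,1)),\qquad \operatorname{supp}B_\pm\subset[-4,4].\tag{3}$$
We use (3) without further comment.

Define
$$\|u\|_k=\|f\|_{W^{k,1}}+\|\mathcal E\|_{W^{k,1}(-5,5)},\qquad [f]=\sup_x\int|\nabla_vf|\,dv .$$
The one-dimensional Sobolev inequality gives
$$\|\partial_x^j\mathcal E\|_\infty+\sup_x\int|\partial^jf|\,dv\le C\|u\|_{j+1}.\tag{4}$$
If $f,\tilde f$ solve the Vlasov equation with fields $\mathcal E,\tilde{\mathcal E}$, then
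$$\Big|\frac d{dt}\|f-\tilde f\|_{L^1}\Big|\le C\iint|\mathcal E-\tilde{\mathcal E}|\,|\nabla_v\tilde f|\le C[\tilde f]\,\|\mathcal E-\tilde{\mathcal E}\|_{L^1}.\tag{5}$$

Let $N\ge2$. Call $u$ *$N$-tame* on a time interval $I$, with $|I|\le1$, if for some $\Lambda\ge1$,
$$\|\partial_x\mathcal E\|_\infty+[f]\le\Lambda^2,\qquad \Lambda e^{\Lambda|I|}\le N,\qquad\|u\|_3\le N\quad\text{on }I.$$

**Lemma 3.** Let $k\ge4$ and let $t_0$ be either endpoint of $I$.

(a) An $N$-tame solution satisfies $\sup_I\|u\|_k\le(N+\|u(t_0)\|_k)^{C_k}$.

(b) Let $\tilde u$ be $N$-tame with $\sup_I\|\tilde u\|_k\le N$. Suppose it solves the Vlasov equation exactly, and solves (2) up to a residual of $L^1_{t,x}$ norm at most $\delta\le N^{-C_k}$. Let smooth data satisfy $\|u(t_0)\|_k\le N$ and $\|u(t_0)-\tilde u(t_0)\|_0\le\delta$. Then the solution $u$ exists on $I$, and $\sup_I\|u-\tilde u\|_{k-1}\le\delta^{1/(2k)}$.

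*Proof.* (a) Let
$$X=\Lambda\|\partial_x^k\mathcal E\|_{L^1}+\sum_{j+|\beta|=k}\Lambda^{|\beta|}\|\partial_x^j\partial_v^\beta f\|_{L^1}.$$
In the differentiated equations, terms containing $k$ derivatives of $u$ arise in four ways:

- one $\partial_v$ falls on an explicit factor $v$;
- one $\partial_x$ falls on a field;
- all derivatives fall on a field, which multiplies $\nabla_vf$;
- the current is differentiated.

Each contributes at most $C_k\Lambda X$. Every other term is a product $\partial_x^i\mathcal E\,\partial^lf$ with $i,l\le k-1$ and $i+l\le k+1$. Either $i\le k-2$ or $l\le2$, so (4) applies to one factor. Hence
$$|X'|\le C_k\Lambda X+C_k\Lambda^k\|u\|_{k-1}^2 .$$
Use Gronwall's inequality and induction on $k$.

(b) Apply Gronwall's inequality to $\|f-\tilde f\|_{L^1}+\Lambda\|\mathcal E-\tilde{\mathcal E}\|_{L^1}$, using (2) and (5). This gives $\|u-\tilde u\|_0\le N^C\delta$. As long as $\|u-\tilde u\|_3\le1$, the solution $u$ is $N^C$-tame, so (a) gives $\|u\|_k\le N^{C_k}$. Interpolation yields $\|u-\tilde u\|_{k-1}\le N^{C'_k}\delta^{1/k}$. This closes the bootstrap and continues the solution. ∎

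## 3. Two profiles

Fix a smooth function $w:\mathbb R\to\mathbb R$ such that:

- $w(Y)=Y$ on $[-1,1]$, and $Yw(Y)>0$ for $Y\ne0$;
- $w$ is constant on $(-\infty,-2]$ and on $[13/4,\infty)$;
- $w=\frac32-(Y-2)^2$ near $Y=2$;
- $w=\sqrt{7-2Y}$ on $[3-\rho_0,3+\rho_0]$, for some small $\rho_0>0$;
- $w'>-1$ on $(-\infty,3)$, and $w<1$ on $(3,\infty)$.

Put $F=ww'\in C_c^\infty$. For $q>0$, the curve $\dot Y=\sqrt q\,w(Y)$ is the unstable manifold of $\ddot Y=qF(Y)$. Near $\sigma=3$ we have the identity
$$\sigma+s\sqrt q\,w(\sigma)-\tfrac12qs^2=\tfrac72-\tfrac12\big(w(\sigma)-s\sqrt q\big)^2.\tag{6}$$
Thus, if this curve is released into the uniform force $-q$, it folds at $Y=7/2$ for all $(s,q)$ near $(1,1)$. The fold occurs at the label $\sigma_c(s,q)$ defined by $w(\sigma_c)=s\sqrt q$.

The next lemma will let us restore this property to any finite order after a perturbation. For $g\in C_c^\infty(-\infty,0)$, let $V_g(s,Y,q)$ solve
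$$\partial_sV_g+\sqrt q\,\partial_Y(wV_g)=qg(s),\qquad V_g=0\ \text{ for }s\ll0 .$$

**Lemma 4.** For each $m$, the linear map that sends $g$ to the $m$-jet of $sV_g(0,\sigma_c(s,q),q)$ at $(s,q)=(1,1)$ is onto.

*Proof.* Let $X_z$ be the flow of the vector field $w$. Integrating along characteristics,
$$w(\sigma)V_g(0,\sigma,q)=q\int g(s')\,w(X_{\sqrt qs'}\sigma)\,ds'.$$
Write $\sigma_c=X_z(3)$, $r=\sqrt q$ and $\psi(z)=w(X_z(3))$. Since $w'(3)\neq0$, the pair $(z,r)$ is a coordinate system near $(0,1)$. In these coordinates our function is $r\int g(s')\psi(z+rs')\,ds'$.

Multiplication by $r$ is invertible on jets. So if the map were not onto, there would be constants $c_{ij}$, not all zero, with
$$\sum_{i+j\le m}c_{ij}\,s^j\psi^{(i+j)}(s)=0\qquad(s<0).$$
This is a nontrivial linear ODE with polynomial coefficients. On the interval where $X_s(3)$ is near $2$, we have $\psi(s)=\frac32\operatorname{sech}^2(\sqrt{3/2}\,(s-s_0))$. This meromorphic function would therefore solve the ODE. But it has infinitely many poles, whereas a solution can be singular only at zeros of the leading coefficient. ∎

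Fix a finite-dimensional space $\mathcal G_m\subset C_c^\infty(-\infty,0)$ on which this map is bijective, and a norm on it.

The second profile is the cross-section of the filament. Write
$$I^\alpha\varphi(\xi)=\frac1{\Gamma(\alpha)}\int(\eta-\xi)_+^{\alpha-1}\varphi(\eta)\,d\eta .$$

**Lemma 5.** Let $\alpha\in[\frac12,\frac35]$ and let $R$ be large. There is a smooth $\varphi\ge0$, supported in $[-2R,2R]$, with $\|\varphi\|_{C^k}\le C_kR$, such that $P=I^\alpha\varphi$ satisfies
$$P=R-F\ \text{ on }[-R,R],\qquad|P|\le CR,\qquad|P^{(k)}|\le C_k\quad(k\ge1).$$
The constants do not depend on $R$ or $\alpha$.

*Proof.* Let $\vartheta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\varphi_0=I^{1-\alpha}(-\vartheta')$ and $\varphi_1=I^{1-\alpha}F'$. Then $I^\alpha\varphi_0=\vartheta$ and $I^\alpha\varphi_1=-F$.

We have $\varphi_0\ge0$ everywhere and $\varphi_0\ge c$ on $[-2,1]$. The function $\varphi_1$ vanishes on $[4,\infty)$, and it and all its derivatives lie in $L^1\cap L^\infty$. Set
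$$\varphi(\eta)=\vartheta(-\eta/R)\big(R^{1-\alpha}\varphi_0(\eta/R)+\varphi_1(\eta)\big).$$
This is nonnegative for large $R$, and the cutoff does not affect $I^\alpha\varphi$ on $[-R,\infty)$. The bounds follow by scaling for the first term, and from $I^\alpha:L^1\cap L^\infty\to L^\infty$ for the second. ∎

Let $C_0$ be an absolute constant with $C_0\ge2+\|P'\|_\infty$ for all these $P$.

## 4. One stage of the cascade

Define scales by
$$\log S_{n+1}=(\log S_n)^4,\quad L_n=e^{(\log S_n)^2},\quad R_n=S_n^3,\quad\theta_n=\frac1{S_{n+2}},\quad M_n=e^{\sqrt{S_n}}.$$
For each fixed $C$, as $S_{n-1}\to\infty$,
$$S_n^C\ll L_n,\quad L_n^C\ll S_{n+1},\quad \theta_n^{-C}\ll e^{S_{n-1}},\quad e^{S_{n-1}^C}\ll M_n,\quad M_n^C\ll e^{S_n}.\tag{7}$$

Let $m\ge24$ be even. An integer $k(m)\ge m$ will be fixed in Section 6. A smooth vacuum state at time $t_n$ (that is, $f=0$ and $E_1=0$) is *$(n,m)$-ready* if there are numbers $y_n,b_n$ and
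$$e^{-2S_{n-1}}\le\ell_n\le e^{-S_{n-1}},\qquad L_n^{1/2}\le\lambda_n\le L_n^2,$$
such that, with $Y=(y-y_n)/\ell_n$:

- **(R1)** $B_+=-b_n+\lambda_n^2\ell_n(F+p)(Y)$, where $\|p\|_{C^{m+5}[-R_n,R_n]}\le1/\lambda_n$.
- **(R2)** $B_-=b_n$ where $Y\ge-R_n$ and $x+t\le2$.
- **(R3)** $|\partial_xB_\pm|\le C_0\lambda_n^2$ everywhere.
- **(R4)** The $\|\cdot\|_{k(m)}$ norm of the state is at most $M_n$.

Put
$$t_n^*=t_n+\frac{S_n+1+2\theta_n}{\lambda_n},\qquad t_{n+1}=t_n^*+\frac{2\theta_n}{\lambda_n},\qquad\mu_n=e^{-S_n/(m-2)}.$$

A *stage* $u^{(n)}$ is the following process. At time $t_n$, add a density $f_n\ge0$, the *seed*, and add a control $\Gamma_n(x+t)$ to $B_-$. Solve (1) until $t_n^*$. Then delete the particles and solve the vacuum equations until $t_{n+1}$. Whenever particles are added or deleted, reset $E_1=-\int_x^\infty\rho$. Section 5 removes these interventions.

**Proposition 6.** Suppose the state is $(n,m)$-ready and $S_{n-1}$ exceeds a threshold $S(m)$. Then a smooth seed and control can be chosen so that the stage exists and has the following properties.

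(a) We have $\|f_n\|_{C^k}\le\mu_n^{1/2}$ for $k\le m/4-2$, and $\|\Gamma_n\|_{C^m}\le\ell_n^{1/2}$. The control is supported in $2t_n+y_n+\lambda_n^{-1}\le x+t\le3$.

(b) The stage splits into four intervals, on each of which it is $e^{S_n^2}$-tame. If the initial state has $\|\cdot\|_k$ norm $N_k$, then for every $k$,
$$\sup\|u^{(n)}\|_k\le(e^{S_n^2}+N_k)^{C(k,m)}.$$
This is at most $M_{n+1}$ for $k\le k(m)$.

(c) At time $t_n^*$, with an absolute constant $C$:

- the particles satisfy $-2S_n^2\le Y\le-S_n^2/2$ and $|v_1-1|\le C\lambda_n\ell_n$;
- $|B_++b_n|\le C\lambda_n^2\ell_n$ for $|Y|\le R_n$;
- $|B_--b_n|\le C\lambda_n^2\ell_n$ for $Y\ge-R_n$ and $x+t\le2$.

(d) The final state is $(n+1,m)$-ready, with $y_{n+1}=y_n+\frac72\ell_n$. It even satisfies (R1) with $m+2$ in place of $m$.

## 5. Proof of the main results, given Proposition 6

### Step 1: infinitely many stages

Take $t_1=y_1=b_1=0$, $\ell_1=e^{-S_0}$, $\lambda_1=L_1$, and
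$$B_+=\lambda_1^2\ell_1F(x/\ell_1),\qquad B_-=0.$$
For large $S_0$ this state is $(1,24)$-ready. Apply Proposition 6 repeatedly, starting with $m_1=24$. Set $m_{n+1}=m_n+2$ if the new state is $(n+1,m_n+2)$-ready and $S_n>S(m_n+2)$. Otherwise set $m_{n+1}=m_n$.

Then $m_n\to\infty$. Indeed, suppose $m_n=m$ for all large $n$. By (b), the logarithm of the $\|\cdot\|_{k(m+2)}$ norm of the $n$th state is at most $C^nS_{n-1}^2$. This is less than $\sqrt{S_n}$ for large $n$. Together with (d), this forces $m_n$ to increase.

The time $T=\lim t_n\le\sum(S_n+2)/\lambda_n$ is finite and tends to zero as $S_0\to\infty$. Also $T-t_n^*=o(1/\lambda_n)$, uniformly in $n$.

### Step 2: moving the seeds into the initial data

Define $\bar u_n$ on $[0,t_{n+1}]$ as follows. On $[t_n,t_{n+1}]$ it equals $u^{(n)}$. From $t_n$, keeping the seed and the control, solve (1) backward. On crossing $t_j^*$, for $j<n$, put back the density that was deleted from $u^{(j)}$ at that time.

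We claim that $\bar u_n$ exists and that
$$\|\bar u_n-\bar u_{n-1}-\Gamma_n\|_{k-1}\le1/M_n\quad\text{on }[0,t_n].\tag{8}$$
Here $\Gamma_n$ denotes the free left-moving wave. The claim is for $k=4$ and all $n\ge2$, and also for each fixed $k$ and all large $n$.

We argue by induction on $n$. The quantity $x+t$ increases along trajectories. By (a) and (c), $\Gamma_n$ therefore meets no particle of $\bar u_{n-1}$. So $\bar u_{n-1}+\Gamma_n$ is an exact solution between deletions. By induction and (a), it is within distance $1$ of $u^{(j)}$ in $\|\cdot\|_3$ during stage $j$. Hence it is $M_n$-tame on each of at most $4n$ intervals covering $[0,t_n]$.

For the stated $k$ and $n$, the $\|\cdot\|_k$ norms of the data at $t_n$ and of all deleted densities are at most $CM_n$. Repeated use of Lemma 3(a) bounds $\|\bar u_{n-1}+\Gamma_n\|_k$ by $M_n^{C^n}$. The same bound holds for $\bar u_n$ while it stays within distance $1$ in $\|\cdot\|_3$.

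At $t_n$ the two solutions differ by at most $C\mu_n^{1/2}$ in $\|\cdot\|_0$. Repeated use of Lemma 3(b) keeps their difference below $\mu_n^{c^n}$. Here $c,C>0$ depend only on $k$. The smallness hypothesis of the lemma holds at every step, and (8) follows, because $m_n\le24+2n$ and
$$c^nS_n/m_n\gg C^n\sqrt{S_n}.$$

By (8) and (a), the data $\bar u_n(0)$ converge in every $C^k$. Their limit $u^0$ satisfies Gauss's law and has $f^0\ge0$. The functions $f^0,E_2^0,B^0$ are smooth and compactly supported.

### Step 3: the deletions do not matter

The density of $\bar u_n(0)$ is a sum of $n$ nonnegative *populations*. Population $j$ is the one deleted at $t_j^*$, and it is bounded by $\mu_j^{1/2}$.

Suppose the true solution $u_n$ with data $\bar u_n(0)$, and with no deletions, is smooth on $[0,t_{n+1}]$. Transport the populations in $u_n$ as well. We prove the following for $j=0,\dots,n$, with the conventions $y_0=-\infty$, $t_0^*=0$ and, in this step only, $t_{n+1}^*=t_{n+1}$.

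> $(H_j)$ In $u_n$, populations $i\le j$ lie in $y<y_j$ during $[t_j^*,t_{n+1}]$. During $[t_j^*,t_{j+1}^*]$, the fields of $u_n$ and $\bar u_n$ agree in $y\ge y_j$, and their populations $i>j$ coincide.

$(H_0)$ is uniqueness. Assume $(H_{j-1})$. We first show that both solutions satisfy
$$|E_1|+|B|\le C\lambda_j^2\ell_j\qquad\text{for }|y-y_j|\le R_j\ell_j,\quad t\ge t_j^*.\tag{9}$$
This zone lies in $y>y_{j-1}$. At time $t_j^*$ the field bounds in (c) hold for both solutions, by (8), (a) and $(H_{j-1})$. Afterwards only populations $i\ge j$ are present in $y\ge y_{j-1}$. Their charge and current are at most $C\sum_{i\ge j}\mu_i^{1/2}\ll\lambda_j^2\ell_j$. Integrating (2) and Gauss's law gives (9).

Use the units $Y=(y-y_j)/\ell_j$ and $W=(v_1-1)/(\lambda_j\ell_j)$. Consider a trajectory with $|Y|\le2S_j^2$ and $|W|\le C$ at some time after $t_j^*$. By (9) and $T-t_j^*=o(1/\lambda_j)$, its coordinate $Y$ varies by $o(1)$ on $[t_j^*,t_{n+1}]$. This has two consequences.

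- In $u_n$, population $j$ stays in $Y<0$, by (c).
- In $\bar u_n$, each population $i>j$ has $Y=\frac72+o(1)$ and $W=o(1)$ at time $t_i^*$. So it lies in $Y>0$ throughout $[t_j^*,t_i^*]$.

No field characteristic enters the half-line $y>y_j$ through its boundary. Now add the $L^1(y>y_j)$ distance between the fields to the $L^1$ distances between the populations $i>j$. This sum vanishes at $t_j^*$. By (2), the first inequality in (5) and Gronwall's inequality, it remains zero. This proves $(H_j)$.

By $(H_n)$ and (R1), the true solution $u_n$ satisfies
$$\|\partial_xB_+(t_{n+1})\|_\infty\ge\tfrac12\lambda_{n+1}^2.\tag{10}$$

### Step 4: conclusion

Suppose the solution with data $u^0$ were smooth on $[0,T]$. By Lemma 3(b), the solutions $u_n$ would exist on $[0,T]$ for large $n$ and be bounded in $\|\cdot\|_3$. This contradicts (10) and (4). Hence $T_*\le T$.

The bounds in Theorem 1 are (3). If $\partial_x(E_2,B)$ stayed bounded, so would $\nabla f$, by Gronwall's inequality and $\partial_xE_1=\rho$. The solution would then continue past $T_*$. This proves Theorem 1. ∎

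*Proof of Corollary 2.* For (a), place the background in $(-10,-8)$. This changes $E_1$ only where there are no particles, and makes it compactly supported. For (c), restrict the solution to $(-5,5)$. The external field never acts on a particle, and $E_2=B=0$ at the walls.

For (b), first work on a circle of length $30$. Add a small smooth density of negative particles, supported in $-10<x<-8$ and $|v|\le1$, that makes the total charge zero. The argument for (3) keeps the velocities bounded. So during $[0,T]$ these particles and their radiation do not reach $|x|\le5$. There the solution agrees with that of Theorem 1 as long as it exists. Its field gradient therefore blows up no later than $T_*$.

Now multiply both densities by a smooth, even, nonnegative bump function of $v_3$ with integral $1$. With the fields $(E_1,E_2,0)$ and $(0,0,B)$, this is an exact three-dimensional solution. It is the only classical solution with its data. The scaling $(f,E,B)\mapsto(r^2f,rE,rB)(rt,rx,v)$ gives any period. ∎

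## 6. Proof of Proposition 6

### 6.1. Coordinates, seed and control

We drop the index $n$ and put hats on quantities of stage $n+1$. Constants $C,c$ depend only on $m$. We write $X\asymp X'$ if $c\le X/X'\le C$, and
$$X\lesssim X'\quad\text{or}\quad X=\tilde O(X')\qquad\text{if }|X|\le M^CX'.$$
By (7), the numbers $\ell^{-1},\lambda,\theta^{-1},\hat L,\hat R$ are $\lesssim1$, while every fixed positive power of $\mu$ is smaller than $M^{-C}$.

The proof uses a finite number of derivatives, depending only on $m$. We take $k(m)$ larger than this number. Put
$$\tau=\mu^m=\mu^2e^{-S},\qquad\alpha=\tfrac12+\tfrac1m .$$
The number $\tau$ will be the thickness of the filament.

Let $A$ satisfy $\partial_xA=B$ and $\partial_tA=-E_2$, with $A=0$ at $t=t_n$, $y=y_n$. Introduce coordinates by
$$t=t_n+\frac{s+S}\lambda,\qquad y=y_n+\ell Y,\qquad v_1=1+\lambda\ell W,\qquad q=v_2+A.$$
Particles are present for $-S\le s\le1+2\theta$. Their equations are
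$$\dot Y=W,\qquad\dot W=\mathcal F:=\frac{E_1+(q-A)B}{\lambda^2\ell},\qquad\dot q=0.$$
At fixed $Y$,
$$\partial_sA=\frac{2B_-}\lambda,\qquad\partial_s\frac{B_+}{\lambda^2\ell}=-\frac1{2\lambda^2}\iint(q-A)f\,dW\,dq.\tag{11}$$

Fix smooth functions $\chi,\zeta,\varpi$ with values in $[0,1]$ as follows.

- $\chi$ is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$.
- $\zeta$ equals $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$.
- $\varpi(z)=z^m$ for $|z|\le\frac12$, $\varpi=1$ for $|z|\ge1$, and $\varpi\ge2^{-m}$ in between.

Take $\varphi,P$ from Lemma 5 with parameters $\alpha$ and $\hat R$. The **seed** is
$$f_n=a\,\chi(Y)\,\chi\Big(\frac{q-1}{\mu^2}\Big)\,\varphi\Big(\frac{W-\sqrt q\,w(Y)}{\mu^2}\Big),\qquad a=\hat L^2\theta^{-1}S^{2/m}\mu^{m/2-3}.$$

The **control** is $\Gamma=\lambda^2\ell\,\gamma\big(s+\frac12\lambda\ell(Y-\frac72)\big)$, where
$$\gamma=g+\ddot K+g_\infty\,\zeta\Big(\frac{s-1-2\theta}\theta\Big),\qquad K(s)=-\zeta\Big(\frac s\theta\Big)\Big[\frac{s^2}2+S^2\varpi\Big(\frac{s-1}\theta\Big)\Big].$$
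It is a function of $x+t$. We multiply it by a fixed cutoff equal to $1$ for $x+t\le2$ and to $0$ for $x+t\ge3$. The parameters $g\in\mathcal G_m$, with $|g|\le\lambda^{-1/2}$, and $g_\infty\in[0,2]$ are chosen later. The $g_\infty$ term does not meet the particles before they are deleted.

The term $\ddot K$ displaces the particles by about $qK$. It carries them far behind the wave at $s=0$, brings them back briefly at $s=1$, and carries them away again.

Each derivative of the seed costs $\tilde O(\mu^{-2})$, and $\|\Gamma\|_{C^m}\le\ell\theta^{-C}$. This proves (a).

The *self-field* is the difference between the fields and those of the vacuum solution with the same control. Call it *small* if it is $\tilde O(\mu)$, together with as many derivatives as are being used. In that case (R1), (R2), (11) and (7) give, for $|Y|\le R$ and $s\le1+2\theta$,
$$\mathcal F=(q+d(s))\big(F(Y)+p(Y)+g(s)+\ddot K(s)\big)+r,\qquad\|r\|_{C^{m+5}}\le\ell^{1/2}.\tag{12}$$
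Here $d(s)=-2b_n(s+S)/\lambda=O(S/\lambda)$. Sections 6.2 and 6.3 assume a small self-field, and Section 6.4 justifies this.

### 6.2. Stretching: $-S\le s\le0$

For $|h|,|q-1|\le\mu$, the *leaf* $(h,q)$ consists of the trajectories that start at $s=-S$ from
$$Y=Y_0,\qquad W=\sqrt q\,w(Y_0)+h,\qquad|Y_0|\le S^2.$$
On it $f=a\chi(Y_0)\chi((q-1)/\mu^2)\varphi(h/\mu^2)$. Let $J=\partial Y/\partial Y_0$ along the leaf.

**Lemma 7.** For $s\le0$, each leaf is a graph $W=\sqrt q\,w(Y)+V(s,Y,h,q)$ covering $|Y|\le S^2$. Moreover:

- $V=O(S^C\lambda^{-1/2})$ in $C^{m+4}_{Y,q}$, and $V=V_g+O(S^C/\lambda)$ in $C^{m+3}_{Y,q}$;
- $c\le J\le Ce^S$, and the seed stays in $|Y|\le CS$;
- at $s=0$, points with $|Y|\le7$ have $|Y_0|\le\frac12$ and $J\asymp e^S$.

*Proof.* Let $D=\partial_s+W\partial_Y$. The graph equation $DW=\mathcal F$ reads
$$DV+\sqrt q\,w'V=\mathcal F-qF=qg+O(S^C/\lambda),\qquad V(-S)=h.$$
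Assume provisionally that $|V|+|V_Y|\le S^{-2}$. Every trajectory then crosses the set $\frac12\le|Y|\le7$ outward and in bounded time. Outside this set, $w'$ is $0$ or $1$. Hence the integrals of $w'$ and of $W_Y$ over any piece of a trajectory are at least $-C$.

For $\partial=\partial_Y^j\partial_q^i$ we obtain
$$D\,\partial V+\big((j+1)\sqrt q\,w'+O(|V_Y|)\big)\partial V=\partial(\mathcal F-qF)+Q.$$
Here $Q$ is a polynomial with bounded coefficients and no constant term. Its arguments are derivatives of $V$ of lower order, or of the same order with more $Y$-derivatives. Integrate these equations in that order. Each integration costs a factor $CS$. This gives the first bound and improves the provisional one.

The difference $V-V_g$ satisfies the same type of equation with right side $O(S^C/\lambda)-V\partial_YV_g$. This gives the second bound. Finally, $J=\exp\int W_Y\,ds$. A trajectory ending in $|Y|\le7$ spends all but a bounded time in $|Y|\le\frac12$, where $w'=1$. ∎

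Call a part of the leaves *laminar* on a time interval if it is a graph with $|W_Y|\le C$, and $\int W_Y\,ds\ge-C$ on every piece of a trajectory. Lemma 7 shows that the leaves are laminar for $s\le0$. On a laminar part, differentiate
$$DW=\mathcal F,\qquad DY_0=0,\qquad D\log J=W_Y$$
in $(Y,h,q)$. The same triangular induction shows that, if the self-field is small in $C^{k+1}$, then
$$\text{all derivatives of }W,\ Y_0,\ \log J\text{ of order at most }k\text{ are }\tilde O(1).\tag{13}$$

Also $\partial_hW=1/J$, since both sides solve $DU+W_YU=0$ with initial value $1$. Thus $dW=dh/J$ at fixed $Y$ and $q$. Since $1/J\le C$ and $|\nabla f|\lesssim a\mu^{-2}J$, a laminar density satisfies
$$\Big\|\int v^\beta f\,dv\Big\|_{C^k_x}+[f]\lesssim a\lesssim\mu\tag{14}$$
for each fixed multi-index $\beta$. This remains true after multiplying $f$ by a smooth transported cutoff.

### 6.3. Free flight: $0\le s\le1+2\theta$

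Label a trajectory by its values $(\sigma,W_0,q)$ at $s=0$, where $|\sigma|\le CS$ and $|W_0|\le C$. By (12), $Z=Y-(q+d)K$ satisfies
$$\ddot Z=(q+d)(F+p)(Y)-2\dot d\dot K+r.\tag{15}$$
It follows that $|Z|\le CS$ and $|Y|\le2S^2$. Outside $[0,\theta]\cup[1-\theta,1+\theta]$ we have $K\le-S^2$, so $F(Y)=0$. Also $\int|\dot K|\le CS^2$. Differentiating (15) in the labels and integrating gives
$$Z=\sigma+sW_0+O(S^C/\lambda),\qquad\dot Z=W_0+O(S^C/\lambda)\qquad\text{in }C^{m+4}_{\sigma,W_0,q}.\tag{16}$$

Since $w'=0$ for $|\sigma|\ge4$, that part of the leaves remains laminar. Using a smooth cutoff in $\sigma$, split the density at $s=0$ as
$$f(0)=f^\flat+f^\sharp,\qquad\operatorname{supp}f^\flat\subset\{|\sigma|\ge5\},\qquad\operatorname{supp}f^\sharp\subset\{|\sigma|\le6\}.$$

### 6.4. The reference solution

**Lemma 8.** The solution of (1) with the seed exists for $-S\le s\le0$. The solution obtained by discarding $f^\sharp$ at $s=0$ exists for $0\le s\le1+2\theta$. Both have small self-fields in $C^k$, for any preassigned $k$.

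*Proof.* The same argument applies on each interval. Let $\mathcal E^{(0)}$ be the source-free evolution of the initial fields. Let $f^{(i)}$ be transported by $\mathcal E^{(i)}$, and let $\mathcal E^{(i+1)}$ solve (2) with the current of $f^{(i)}$.

By (14), any fixed number of these iterates have small self-fields and $[f^{(i)}]\lesssim\mu$. Each step loses one derivative. By (5),
$$\|\mathcal E^{(i+1)}-\mathcal E^{(i)}\|_{L^\infty_tL^1}\le C\|f^{(i)}-f^{(i-1)}\|_{L^\infty_tL^1}\lesssim\mu\,\|\mathcal E^{(i)}-\mathcal E^{(i-1)}\|_{L^\infty_tL^1}.$$
So $(f^{(i)},\mathcal E^{(i)})$ solves (2) with residual $\tilde O(\mu^i)$.

By (R3) we have $|\partial_Y\mathcal F|\le C$, and we may take $\Lambda=C\lambda$ in the definition of tameness. Hence, for a fixed $k'$, this pair is $N$-tame and has $\|\cdot\|_{k'}$ norm at most $N=e^{C_{k'}S}$. Here $C_{k'}$ does not depend on $i$.

Since $\mu=e^{-S/(m-2)}$, we can choose $i$, depending only on $k'$ and $m$, so that Lemma 3(b) gives an exact solution within distance $\mu$ in $\|\cdot\|_{k'-1}$. Time derivatives of the self-field are recovered from (2) and the velocity moments of the Vlasov equation. On the first interval, take $k'$ large enough to supply all the derivatives needed on the second. ∎

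Call the second solution the *reference solution*, and write $\mathcal E^\flat,A^\flat,\mathcal F^\flat$ for its fields, potential and force. It depends continuously on $g$. Let $\Psi_s$ be its flow from $s=0$. The derivatives of $\Psi_s$ and of its inverse are $\tilde O(1)$.

Let $Y^0(s,\sigma,q)$ be the position under $\Psi_s$ of the point $\sigma$ on the leaf $h=0$. By Lemma 7 and (16),
$$Y^0=\sigma+s\sqrt q\,w(\sigma)+qK(s)+o(1)\qquad\text{in }C^2_{\sigma,q}.\tag{17}$$

### 6.5. Tuning the fold

For $|s-1|\le\theta/2$ and $|\sigma-3|\le\rho_0$, we have $\partial_\sigma^2Y^0\le-c$, and $Y^0$ has a unique critical point in $\sigma$. Write the critical value as
$$Y_c(s,q)=Z_c(s,q)-(q+d)S^2\Big(\frac{s-1}\theta\Big)^m .$$
Thus $Z_c$ is the critical value of $Z-(q+d)s^2/2$ along the leaf. Put $\Omega=(1+d(1))S^2\theta^{-m}$.

**Lemma 9.** One can choose $g$ so that all derivatives of $Z_c-\frac72$ of order at most $m$ vanish at $(1,1)$. For this choice,
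$$Y_c=\tfrac72-\Omega(s-1)^m+\mathcal R,\tag{18}$$
where $\mathcal R$ has zero $m$-jet at $(1,1)$ and $\|\mathcal R\|_{C^{m+1}}\lesssim1$. Moreover,
$$\partial_qY_c\le-|s-1|^m\qquad\text{for }\mu\le|s-1|\le\theta/2,\quad|q-1|\le\mu.\tag{19}$$

*Proof.* At $s=1$, the derivatives of $K$ of order less than $m$ equal those of $-s^2/2$. Also $F$ vanishes near $7/2$. So (15) shows that $\partial_s^iZ(1)=O(S^C/\lambda)$ for $2\le i\le m$, in $C^{m+3-i}_{\sigma,q}$ near $(3,1)$.

By Lemma 7 and (16), the Taylor polynomial in $s$ of degree $m$ of $Z-(q+d)s^2/2$ is therefore
$$\sigma+s\sqrt q\,w(\sigma)-\tfrac12qs^2+sV_g(0,\sigma,q)+O(S^C/\lambda).$$
The first variation of a nondegenerate critical value is the perturbation evaluated at the critical point. By (6), the $m$-jet of $Z_c-\frac72$ is thus the jet in Lemma 4, plus $O(|g|^2+S^C/\lambda)$.

Identifying jets with $\mathcal G_m$, we obtain a continuous map $g\mapsto g+O(S^C/\lambda)$ on the ball $|g|\le\lambda^{-1/2}$. It has a zero by Brouwer's theorem. This gives (18).

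To prove (19), write (15) as a first-order system in the variable $(s-1)/\theta$. All derivatives of $Z$ and $\dot Z$ in this variable and in $(\sigma,q)$, up to order $m+3$, are $O(S^C)$. The same then holds for $Z_c$ and $\partial_sZ_c$, up to order $m+1$. Hence the derivatives of $\partial_qZ_c$ of order $m$ in $(s,q)$ are $O(S^C\theta^{1-m})$. Taylor's theorem gives
$$|\partial_qZ_c|\le S^C\theta^{1-m}(|s-1|+|q-1|)^m .$$
In the range of (19), this is much smaller than $S^2\theta^{-m}|s-1|^m$, because $S^C\theta\ll1$. ∎

We fix this $g$ from now on.

### 6.6. The filament over a point

By (13), a partition of unity in $\sigma$ splits $f^\flat$ and $f^\sharp$ into $\tilde O(1)$ pieces $f_{(i)}$, on each of which $J$ varies by at most a factor $2$. Let $\delta_i$ be a value of $\mu^2/J$ on the $i$th piece. Then $c\tau\le\delta_i\le C\mu^2$, and $\delta_i\asymp\tau$ for the pieces of $f^\sharp$.

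Since $\partial_hW=1/J$, the piece $f_{(i)}$ is supported in a *tube*. This is a neighbourhood of width $\tilde O(\delta_i)$ of a segment of the leaf $h=0$, with $|q-1|\le\mu^2$. Moreover,
$$|\partial^jf_{(i)}|\lesssim a\delta_i^{-j}.\tag{20}$$

Call $|s-1|\le\mu^{3/4}$ the *window*. Set $\omega(s)=\mu^{-1}$ in the window and $\omega(s)=\mu$ outside it.

**Lemma 10.** For any such tube $\mathcal T$ and all $s,Y$,
$$a\delta_i^{-1}\,\big|\{(W,q):(Y,W,q)\in\Psi_s\mathcal T\}\big|\lesssim\omega(s).$$

*Proof.* Thicken this set by $\delta_i$ in $Y$ and pull it back by the volume-preserving map $\Psi_s$. The result lies in a larger tube, still of width $\tilde O(\delta_i)$. So the measure in question is $\lesssim|\Sigma|$, where
$$\Sigma=\{(\sigma,q):|Y^0(s,\sigma,q)-Y|\lesssim\delta_i\}.$$
A rectangle on which $\partial_\sigma Y^0\ge c$ or $\partial_qY^0\le-c$ contributes $\tilde O(\delta_i)$ to $|\Sigma|$. This suffices because $a\lesssim\mu$. By (17),
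$$\partial_\sigma Y^0=1+sw'+o(1),\qquad\partial_qY^0=\tfrac12sw+K+o(1).$$

- The first is at least $c$ if $s\le\theta$, or if $|s-1|\le\theta/2$ and $\sigma\le3-\rho_0$.
- The second is at most $-c$ if $s\ge\theta$ and $|s-1|\ge\theta/2$, since then $K\le-2^{-m}S^2$.
- The second is also at most $-c$ if $|s-1|\le\theta/2$ and $\sigma\ge3+\rho_0$, since then $w\le1-c$.

There remains the case $|s-1|\le\theta/2$, $|\sigma-3|\le\rho_0$. Here $\delta_i\asymp\tau$ and the critical point is nondegenerate, so
$$|\Sigma|\lesssim\tau\int_{|q-1|\le\mu^2}\big(|Y_c(s,q)-Y|+\tau\big)^{-1/2}dq.$$
This is always $\tilde O(\tau^{1/2}\mu^2)$. Outside the window it is $\tilde O(\tau\mu^{1-3m/8})$, by (19). Multiplying by $a/\tau$ gives $\tilde O(\mu^{-1})$ and $\tilde O(\mu^{m/8-2})$ respectively. Finally, $m\ge24$. ∎

### 6.7. The emitted wave

Define the scaled norm
$$|G|_k=\sum_{j\le k}\tau^{j-1}\|\partial_Y^jG\|_\infty .$$
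By (11), the wave emitted by $f^\sharp$ when it follows the reference flow is
$$\beta(s,Y)=-\frac1{2\lambda^2}\int_0^s\!\!\iint(q-A^\flat)\,f^\sharp\circ\Psi_{s'}^{-1}\,dW\,dq\,ds'.$$
By (20) and Lemma 10, $|\partial_s\beta|_k\lesssim\omega$ for each fixed $k$. Therefore
$$|\beta|_k\lesssim\mu\ \text{ before the window},\qquad|\beta|_k\lesssim\mu^{-1/4}\ \text{ at all times}.\tag{21}$$

**Lemma 11.** There are $\kappa\asymp1$ and $\hat\lambda\asymp\hat L$ such that, after the window,
$$\Big|\beta+\frac{\hat\lambda^2}{\lambda^2}\,\kappa\tau\,P\Big(\frac{Y-7/2}{\kappa\tau}\Big)\Big|_{m+7}\lesssim\mu^{1/4}.$$

*Proof.* It suffices to bound this difference by $\tilde O(\mu^{1/2})$ in $|\cdot|_0$. Interpolation with (21) at order $4(m+7)$ then gives the result. By the proof of Lemma 10, times outside the window and labels with $|\sigma-3|>\rho_0$ contribute $\tilde O(\mu)$. On the remaining part, $\chi(Y_0)=1$.

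*The integral in $W$.* Use $\eta=h/\mu^2$ as a label in place of $W_0$, so that $dW_0=\tau(e^S/J)\,d\eta$. By the Morse lemma with parameters, the position of a particle is $\tilde Y_c(s,q,\eta)-z^2$, where $\partial z/\partial\sigma\asymp1$. By (13), (16) and Lemma 7, there are constants $\kappa,\kappa_1\asymp1$ such that, in the window,
$$\tilde Y_c(s,q,0)=Y_c(s,q),\qquad\partial_\eta\tilde Y_c=\kappa\tau\big(1+\tilde O(\mu^{3/4})\big),$$
$$(q-A^\flat)\,\frac{e^S}J\,\frac{\partial\sigma}{\partial z}=\kappa_1+\tilde O(\mu^{3/4}+|z|).$$

The flow preserves area. So the $W$-integral is the density in $Y$ of the image of the measure $(q-A^\flat)f^\sharp\,d\sigma\,dW_0$. The image of $dz$ has density $(\tilde Y_c-Y)_+^{-1/2}$. Substituting $(\tilde Y_c-Y_c)/(\kappa\tau)$ for $\eta$, we find that the $W$-integral equals
$$a\,\chi\Big(\frac{q-1}{\mu^2}\Big)\tau^{1/2}\Big[\frac{\kappa_1}{\sqrt\kappa}\,H\Big(\frac{Y-Y_c}{\kappa\tau}\Big)+\tilde O(\mu^{3/4})\Big],\qquad H=\sqrt\pi\,I^{1/2}\varphi .$$
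The term $\tilde O(|z|)$ and the restriction on $\sigma$ contribute only $\tilde O(\tau^{1/2})$ inside the bracket.

*The integral in $s$.* Note that $|H(\xi)|\lesssim(1+|\xi|)^{-1/2}$. For $\mu^2\le|s-1|\le\mu^{3/4}$, (18) lets us write $Y_c=\frac72-\Omega\tilde s^m$ with $d\tilde s/ds=1+\tilde O(\mu^{3/4})$. The omitted interval $|s-1|\le\mu^2$ costs $\tilde O(\mu^2)$. Extending the $\tilde s$-integral to $\mathbb R$ costs at most
$$\tilde O(\tau^{1/2})\,\sup_{X\in\mathbb R}\int_{|\tilde s|\ge\mu^{3/4}/2}|X-\tilde s^m|^{-1/2}d\tilde s\ \lesssim\ \tau^{1/2}\mu^{\frac34(1-\frac m2)}\le\mu^2 .$$
Put $\xi=(Y-\frac72)/(\kappa\tau)$. Uniformly in $Y$ and $q$, the integral of $H$ over the window is therefore
$$\Big(\frac{\kappa\tau}\Omega\Big)^{1/m}\int_{\mathbb R}H(\xi+z^m)\,dz+\tilde O(\mu^{3/2}).$$
By the Beta integral, $\int H(\xi+z^m)\,dz=c_mI^\alpha\varphi(\xi)=c_mP(\xi)$ with $c_m>0$.

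Integrating in $q$ gives
$$\beta=-\kappa_2\lambda^{-2}a\mu^3\tau^{1/2}\Omega^{-1/m}\big(P(\xi)+\tilde O(\mu^{1/2})\big),\qquad\kappa_2\asymp1 .$$
Our choice of $a$ makes $a\mu^3\tau^{1/2}\Omega^{-1/m}\asymp\hat L^2\tau$. This defines $\hat\lambda$. ∎

### 6.8. The reaction of the wave on the plasma

Now consider the true solution for $s\ge0$, with both $f^\flat$ and $f^\sharp$ present. Put $k=m+7$ and
$$G(s)=\frac{|\mathcal E-\mathcal E^\flat|_k}{\lambda^2\ell},\qquad\nu(s)=\int_0^sG .$$
We work on the maximal interval on which the solution exists and $\nu\le1$.

By (11), $|A-A^\flat|_k\le\lambda^2\ell\,\nu$. Hence $|\mathcal F-\mathcal F^\flat|_k\le C(G+\nu)$, and the same bound holds for its $q$-derivative. In particular, $\int\|\partial_Y\mathcal F\|_\infty\,ds\le C$.

Let $\Delta$ be the difference between the true and reference backward flows from time $s$ to time $0$. Differentiate the characteristic equations, with $q$ as a parameter. Gronwall's inequality and induction on $j$ give
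$$|\partial^j\Delta|\lesssim\tau^{1-j}\nu\qquad(0\le j\le k).$$

Let $\tilde f=f-f(0)\circ\Psi_s^{-1}$. By (20) and the mean value theorem, the $j$th derivatives of the $i$th piece of $\tilde f$ are $\tilde O(a\delta_i^{-1}\tau^{1-j}\nu)$. Since $\tau\le C\delta_i$, that piece is supported in the $\Psi_s$-image of a tube. Lemma 10 gives
$$\tau^{j-1}\iint|\partial^j\tilde f|\,dW\,dq\lesssim\omega\nu,\qquad\tau^j\iint|\partial^jf|\,dW\,dq\lesssim\mu,\qquad[f]\lesssim\omega.\tag{22}$$

We estimate the contributions to $(\mathcal E-\mathcal E^\flat)/(\lambda^2\ell)$ in the norm $|\cdot|_k$.

- The current of $\tilde f$ contributes $\tilde O(\int_0^s\omega\nu)$ to $B_\pm$.
- The current $-(A-A^\flat)\int f\,dv$ contributes $\tilde O(\mu)$ to $B_\pm$.
- The current of $f^\sharp\circ\Psi_s^{-1}$ contributes $\beta$ to $B_+$.
- The same current contributes $\tilde O(a)$ to $B_-$. Indeed, each particle crosses a line $x+t=\text{const}$ at most once, with relative speed at least $1$. So the $(t,v)$-measure of the support along that line is at most the volume of the tubes, which is $\tilde O(\tau)$. Now use (20).
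- The contribution to $E_1$ is $\tilde O(\mu)$. Indeed, $f^\sharp$ and $\tilde f$ have $L^1$ norms $\tilde O(a\tau)$, and Gauss's law bounds the derivative terms by $\tilde O(\tau\omega)$.

Therefore
$$\frac{\mathcal E-\mathcal E^\flat}{\lambda^2\ell}=(0,\beta,0)+\tilde O\Big(\mu+\int_0^s\omega\nu\Big)\qquad\text{in }|\cdot|_k.\tag{23}$$

By (21) and $\nu\le1$, we get $G\lesssim\mu$ before the window and $G\lesssim\mu^{-1/4}$ in it. Thus $\nu\lesssim\mu^{1/2}$ until the window ends. It follows that the error in (23) is $\tilde O(\mu^{1/4})$ at all times.

After the window, Lemma 11 gives $G\le C\hat R\hat\lambda^2$. This period has length at most $2\theta$, and $\theta\hat R\hat\lambda^2\ll1$ by (7). So $\nu\le\frac12$, which closes the bootstrap. The resulting $C^k$ bounds continue the solution to $s=1+2\theta$.

### 6.9. End of the proof

Property (c) follows from (16), Lemma 8, (23) and the formula for the control.

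Set $\hat y=y_n+\frac72\ell$ and $\hat\ell=\kappa\tau\ell$. Then $e^{-2S}\le\hat\ell\le e^{-S}$. Let $-\hat b$ be the value of $B_+$ at $y=\hat y$ and time $t_n^*$. Since $F(\frac72)=0$, we have $\hat b=b_n+o(\lambda^2\ell)$. Choose $g_\infty=1+o(1)$ so that
$$b_n+\lambda^2\ell(g_\infty-1)=\hat b .$$
During the vacuum interval, $B_+$ is unchanged as a function of $y$, while $B_-$ moves left by $4\theta/(\lambda\ell)\gg R$ in $Y$. At time $t_{n+1}$ the left-moving radiation of the particles has left $Y\ge-R$, and the control has reached its final value there. This gives (R2).

By Lemma 11 and (23), with $\xi=(y-\hat y)/\hat\ell$,
$$B_+=B_+^\flat-\hat\lambda^2\hat\ell\,\big(P(\xi)+\tilde O(\mu^{1/4})\big)\qquad\text{in }C^{m+7}_\xi(\mathbb R).$$
We have $|\partial_xB_\pm^\flat|\le C_0\lambda^2+1$, and the higher derivatives are $\tilde O(1)$. Together with (23) for $B_-$, this gives (R3). Since $P=\hat R-F$ on $[-\hat R,\hat R]$, it also gives (R1), with
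$$\|\hat p\|_{C^{m+7}[-\hat R,\hat R]}\le C\hat R\lambda^2/\hat\lambda^2+\tilde O(\mu^{1/4})\le1/\hat\lambda .$$

For (b), the estimates (14), (22) and (23) allow these choices of $\Lambda$:

| Interval | $\Lambda$ | Length in $t$ |
|---|---|---|
| before the window | $C\lambda$ | at most $(S+1)/\lambda$ |
| the window | $\tilde O(\mu^{-1/2})$ | at most $\mu^{3/4}$ |
| from the window to $t_n^*$ | $C\hat\lambda$ | at most $\theta$ |
| the vacuum interval | $C\hat\lambda$ | at most $\theta$ |

In each case $\Lambda e^{\Lambda|I|}$ and $\|u\|_3$ are at most $e^{CS}\le e^{S^2}$. For every $k$, the explicit seed and control have $\|\cdot\|_k$ norms at most $(e^S+N_k)^{C(k,m)}$. Lemma 3(a) now gives (b), and with (7) it gives (R4). This proves (d) and completes the proof of Proposition 6. ∎
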